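# An Itô theorem for fractional Brownian motion: well-posedness at the sharp regularity threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $dX=b(X)\,dt+\sigma(X)\,dB$, where $B$ is a multidimensional fractional Brownian motion of Hurst index $H>1/4$ and $\sigma$ may be degenerate. Young and rough path theory need $1/H$ derivatives of $\sigma$ for uniqueness. For $H>1/2$ we prove that Lipschitz coefficients suffice, as in Itô's theorem. For $1/4<H\le 1/2$ we prove that any regularity above $1/(2H)$ gives a canonical, locally Lipschitz solution flow, which is the almost sure limit of the Wong–Zakai approximations. This includes coefficients for which the rough equation is not defined. Throughout the range of the deterministic existence theorem, the rough equation almost surely has a unique solution for all initial data at once. Both thresholds are sharp.

## 1. Introduction

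Let $B=(B^1,\dots,B^m)$ consist of independent fractional Brownian motions (fBm) of index $H$. Consider in $\mathbb R^d$ the equation

$$dX_t=b(X_t)\,dt+\sum_{i=1}^m\sigma_i(X_t)\,dB^i_t,\qquad t\in[0,1].\tag{1}$$

**Notation.** For $\gamma=k+\alpha$ with $k$ an integer and $0<\alpha\le1$, $\mathrm{Lip}^\gamma$ is the space of bounded functions with $k$ bounded derivatives, the last being $\alpha$-Hölder. Its norm is $\|\cdot\|_\gamma$. For a path $w$ we write $w_{s,t}=w_t-w_s$, and $[w]_\beta$ for its Hölder seminorm.

A *flow* is a continuous map $(s,t,x)\mapsto\phi_{s,t}(x)$ with $\phi_{s,s}=\mathrm{id}$ and $\phi_{r,t}\circ\phi_{s,r}=\phi_{s,t}$ for all $s,r,t\in[0,1]$, in any order. Let $B^n$ be the polygonal interpolation of $B$ with mesh $1/n$. The *Wong–Zakai flow* $\phi^n$ is the flow of (1) with $B^n$ in place of $B$.

### Previous results

The deterministic theory applies to (1) for $H>1/4$ [L, NR, CQ, D, FV]. It gives existence for $\sigma\in\mathrm{Lip}^\gamma$ with $\gamma>1/H-1$, and uniqueness for $\gamma>1/H$. Hu and Nualart [HN] obtained these two thresholds by fractional calculus for $1/3<H\le1/2$, and raised the Wong–Zakai problem for fBm. Friz and Riedel [FR] proved the almost sure rate $2H-\frac12-\varepsilon$ for sufficiently smooth coefficients when $1/4<H\le 1/2$. This exponent is optimal [NTU].

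Davie [D] showed that the thresholds are sharp for general rough drivers. He also showed that for the Itô lift of Brownian motion and a fixed $\sigma$, almost sure uniqueness holds for $\gamma>1$.

For fBm, the uniqueness threshold was lowered by Matsuda and Perkowski [MP]. The best result I know is due to Matsuda and Mayorcas [MM]. They prove uniqueness among *adapted* solutions when $\sigma$ is *elliptic*, $H>1/3$, and
$$\gamma>\max\{1/(2H),\ 1/H-1\}.$$
They leave open path-by-path uniqueness, the existence of a flow, and stability in the coefficients. For general degenerate $\sigma$ and $H\neq1/2$, I know of no earlier improvement on the exponent $1/H$.

### New results

No ellipticity or bracket condition is assumed. The exceptional null sets depend on $(b,\sigma)$, but not on the initial data. For $H>1/2$, a *solution* is any path that is Hölder of some order greater than $1-H$ and satisfies (1) in Young's sense. It need not be adapted.

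**Theorem 1.** *Let $H>1/2$ and let $b,\sigma$ be Lipschitz. Almost surely, for every $(s,x)$, equation (1) has exactly one solution with $X_s=x$. The solutions form a flow $\phi$ that is locally Hölder in $x$ of every order less than $1$, and $\phi^n\to\phi$ locally uniformly.*

For $1/4<H\le1/2$, let $\mathbf B^w$ be the iterated integrals of the canonical lift of $B$. For a word $w=i_1\cdots i_k$, put $\sigma_w=(\sigma_{i_1}\cdot\nabla)\cdots(\sigma_{i_k}\cdot\nabla)\,\mathrm{id}$. If $\sigma$ has regularity greater than $1/H-1$, we can define
$$\mathcal E_{s,t}(x)=x+b(x)(t-s)+\sum_{1\le|w|\le\lfloor1/H\rfloor}\sigma_w(x)\mathbf B^w_{s,t}.$$
A *rough solution* is a continuous path $Y$ such that $\sum_k|Y_{t_{k+1}}-\mathcal E_{t_k,t_{k+1}}(Y_{t_k})|\to0$ as the mesh of the partition tends to zero. This includes solutions in Davie's sense.

**Theorem 2.** *Let $1/4<H\le1/2$ and $1/(2H)<\gamma\le2$. Let $b\in\mathrm{Lip}^1$ and $\sigma\in\mathrm{Lip}^\gamma$. There is a random flow $\phi$ with the following properties.*

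**(a)** *Almost surely, $\phi_{s,t}$ is locally Lipschitz, uniformly in $s,t$. For every $R$ and every $\kappa<\gamma H-\frac12$,*
$$\sup_{s,t\in[0,1],\ |x|\le R}|\phi^n_{s,t}(x)-\phi_{s,t}(x)|=O(n^{-\kappa})\quad\text{almost surely}.$$

**(b)** *Almost surely, every trajectory $X$ of $\phi$ solves the Stratonovich equation*
$$X_{s,t}=\int_s^tb(X_r)\,dr+\lim_{\delta=2^{-j}\to0}\ \sum_{r\in\delta\mathbb Z\cap[s,t-\delta]}\frac{\sigma(X_r)+\sigma(X_{r+\delta})}2\,B_{r,r+\delta}.$$

**(c)** *If $(b_k,\sigma_k)$ is bounded in $\mathrm{Lip}^1\times\mathrm{Lip}^\gamma$ and converges locally uniformly to $(b,\sigma)$, then the flows converge locally uniformly in probability. Thus $\phi$ is the unique continuous extension of the rough path flow from smooth coefficients.*

**(d)** *Suppose also that $\sigma\in\mathrm{Lip}^{\gamma'}$ for some $\gamma'>1/H-1$. Then almost surely, for every $(s,x)$, the path $\phi_{s,\cdot}(x)$ is the unique rough solution on $[s,1]$ starting at $x$.*

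Since $1/H-1\ge1/(2H)$, part (d) gives uniqueness under the regularity hypothesis of the *existence* theorem of [HN]. Parts (a)–(c) go below that hypothesis. For example, at $H=1/3$ the deterministic theory needs $\gamma>2$ for existence and $\gamma>3$ for uniqueness, whereas Theorem 2 constructs the flow for $\gamma>3/2$. For $\gamma=2$, part (a) already gives the optimal convergence exponent.

**Theorem 3.** *Let $1/4<H<1/2$ and $1<\gamma<1/(2H)$. There are a constant vector field $b$ and vector fields $\sigma_1,\sigma_2\in\mathrm{Lip}^\gamma$ on $\mathbb R^4$ such that, almost surely, no subsequence of $\phi^n$ converges locally uniformly.*

For $H\ge1/2$ the threshold $1$ is sharp for a classical reason. If $\gamma<1$ is close to $1$, both $0$ and $\operatorname{sgn}(B)\,|(1-\gamma)B|^{1/(1-\gamma)}$ solve $dX=|X|^\gamma\circ dB$. So the critical regularity for a solution flow is
$$\max\{1,\ 1/(2H)\}\qquad\text{for every }H\in(1/4,1).$$

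We do not treat the endpoint $\gamma=1/(2H)$ for $H\le1/2$. When $\gamma\le1/H-1$, the solution is characterized by (a) or (c); we do not claim that (b) alone determines it. The elliptic results of [MM] with $\gamma<1$ are complementary to ours.

### Method

Halving a time step $\delta$ changes the linearized equation by about $\delta^{\gamma H}$. Adding these errors in absolute value requires $\gamma H>1$. We show that they cancel like independent centred variables, so that $\gamma H>1/2$ suffices. The cancellation comes from time reversal. A trajectory is adapted to the past when labelled by its starting point, and to the future when labelled by its endpoint.

Forward–backward martingale decompositions are due to Lyons and Zheng [LZ]. Lemma 7 is modelled on their discrete form in [NPSS]. Bass, Hambly and Lyons [BHL] used reversibility to construct Lévy areas of Markov processes. Deducing path-by-path uniqueness from regularity of a flow follows [D] and [S].

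## 2. The case $H>1/2$

**Lemma 4.** *One can write $B=B^++B^-$, where $B^\pm$ are constant multiples of fBms of index $H$, with the following property. Let $u$ be an $\mathbb R^m$-valued process on $[s,t]\subset[0,1]$, Hölder of order greater than $1/2$, with $|u|\le L$. If each $u_r$ is a function of the increments of $B$ on $[s,r]$, then*
$$\mathbb E\exp\int_s^tu\cdot dB^+\le\exp\frac{L^2}{8\sin^2\pi H}.$$
*If each $u_r$ is a function of the increments of $B$ on $[r,t]$, the same bound holds with $B^-$.*

*Proof.* We use the classical relation between left and right fractional integrals [SKM, §11]. Put $a=H-\frac12$ and
$$k^+_{s,t}(r)=c\big[(r-s)_+^a-(r-t)_+^a\big],\qquad k^-_{s,t}(r)=c\big[(t-r)_+^a-(s-r)_+^a\big],$$
with $c$ chosen so that $\|k^\pm_{s,t}\|_{L^2(\mathbb R)}=(t-s)^H$. These kernels are nonnegative and additive in the interval. Moreover, $k^+_{s,t}$ is supported in $[s,\infty)$ and $k^-_{s,t}$ in $(-\infty,t]$. Their Fourier transforms are
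$$c\,\Gamma(1+a)\,|\xi|^{-a}e^{\mp i\pi a\operatorname{sgn}(\xi)/2}\,\widehat{1_{[s,t]}}(\xi).$$
Let $R$ be the orthogonal operator on real $L^2(\mathbb R)$ with multiplier $e^{-i\pi a\operatorname{sgn}\xi}$. Then $Rk^-_{s,t}=k^+_{s,t}$ and $R+R^{-1}=2\sin(\pi H)\,I$.

Take the Mandelbrot–Van Ness representation $B_{s,t}=M(k^-_{s,t})$, where $M$ is an $\mathbb R^m$-valued white noise. Then $\widetilde M=M\circ R^{-1}$ is also a white noise, and $B_{s,t}=\widetilde M(k^+_{s,t})$. Define
$$B^+_{s,t}=\frac{M(k^+_{s,t})}{2\sin\pi H},\qquad B^-_{s,t}=\frac{\widetilde M(k^-_{s,t})}{2\sin\pi H}.$$
Their sum is $B_{s,t}$.

In the forward case, a left Riemann sum for $2\sin(\pi H)\int u\cdot dB^+$ is the Itô integral against $M$ of
$$v_r=\sum_ju_{t_j}k^+_{t_j,t_{j+1}}(r).$$
The support properties show that $v$ is adapted to $M$. Positivity gives $|v|\le Lk^+_{s,t}$, so $\int|v|^2\le L^2$. The exponential martingale bound proves the claim for the Riemann sum, and Fatou's lemma proves it for the Young integral. In the backward case, use right Riemann sums and the backward filtration of $\widetilde M$. ∎

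**Proposition 5.** *Let $b,\sigma$ be smooth on a flat $d$-dimensional torus $\mathbb T$, with Lipschitz constants at most $K$. For every $1\le p<\infty$, their Young flow satisfies*
$$\sup_{0\le s\le t\le1}\mathbb E\int_{\mathbb T}|\nabla\phi_{s,t}(x)|^p\,dx\le C(p,K,H,m,\mathbb T).$$

*Proof.* Treat the drift as component $0$: set $\sigma_0=b$, $B^0_t=B^{0,+}_t=t$ and $B^{0,-}=0$. Put $A_i=\nabla\sigma_i$. On $\mathbb T\times S^{d-1}$, with its normalized volume, consider the vector fields
$$V_i(x,v)=\big(\sigma_i(x),\ A_iv-\langle v,A_iv\rangle v\big).$$
Their flow $\Phi$ transports points and tangent directions. Their divergences
$$D_i=2\operatorname{tr}A_i-d\langle v,A_iv\rangle$$
are bounded in terms of $K$ and $d$.

For smooth functions $g=(g_i)$, set
$$I_g(z)=\int_s^tg(\Phi_{s,r}z)\cdot dB_r,\quad I^+_g(z)=\int_s^tg(\Phi_{s,r}z)\cdot dB^+_r,\quad I^-_g(z)=\int_s^tg(\Phi_{t,r}z)\cdot dB^-_r.$$
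These are pathwise Young integrals, so $I_g=I_g^++I_g^-\circ\Phi_{s,t}$. By Liouville's formula, the Jacobian determinant of $\Phi_{s,t}$ is $e^{I_D}$. With $f=2g-D$ we have
$$2I_g=I_f^++\big(I_f^-\circ\Phi_{s,t}+I_D\big).$$
Apply Cauchy–Schwarz, and change variables by $\Phi_{s,t}$ in the second factor:
$$\mathbb E\int e^{I_g}\le\Big(\mathbb E\int e^{I_f^+}\Big)^{1/2}\Big(\mathbb E\int e^{I_f^-}\Big)^{1/2}.$$
Lemma 4 bounds both factors in terms of $\|f\|_\infty$ and $H$. Finally, take $g_i=p\langle v,A_iv\rangle$. Then $e^{I_g(x,v)}=|\nabla\phi_{s,t}(x)v|^p$, and integration in $v$ proves the claim. ∎

**Proof of Theorem 1.** Fix $1/2<\beta<H$. Young's inequality on short intervals gives the standard bound $[Y]_\beta\le C(1+|Y_s|)$ for every solution. The same bound holds for the approximations, since $[B^n]_\beta\le3[B]_\beta$. By modifying the coefficients outside a sequence of growing balls, we may therefore assume that they are periodic. Young's inequality then gives
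$$|Y_{s,t}-b(Y_s)(t-s)-\sigma(Y_s)B_{s,t}|\le C|t-s|^{2\beta}\tag{2}$$
for every solution. Here $C$ depends only on $[B]_\beta$ and the $\mathrm{Lip}^1$ norms of the coefficients.

Choose $\theta<1$ and $\varepsilon>0$ with $\rho:=2\beta\theta-1-\varepsilon>0$. Let $\phi^{[j]}$ be the flow of the coefficients mollified at length $4^{-j}$. Use Proposition 5 with large $p$, Morrey's inequality and Borel–Cantelli. Almost surely, there is a constant $C$ such that
$$|\phi^{[j]}_{s,t}(x)-\phi^{[j]}_{s,t}(y)|\le C2^{j\varepsilon}|x-y|^\theta\tag{3}$$
for all $j$, all $s\le t$ in $2^{-j}\mathbb Z\cap[0,1]$, and $|x-y|\le1$.

Let $Y$ be any solution. By (2), its discrepancy from $\phi^{[j]}$ over one grid step is at most $C2^{-2\beta j}$. Telescoping and using (3), we obtain for grid times $s\le t$
$$|Y_t-\phi^{[j]}_{s,t}(Y_s)|\le C\,2^j\,2^{j\varepsilon}\,2^{-2\beta\theta j}=C2^{-j\rho}.$$
Rounding a time to the grid changes $Y$ by at most $C2^{-j\beta}$, and $\beta\theta-\varepsilon\ge\rho$. Hence any two solutions on any interval $[s,t]$, with $|Y_s-Y'_s|\le1$, satisfy
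$$|Y_t-Y'_t|\le C2^{j\varepsilon}|Y_s-Y'_s|^\theta+C2^{-j\rho}\qquad\text{for all }j.$$
Letting $j\to\infty$ proves uniqueness. Optimizing in $j$ gives the Hölder exponent $\theta\rho/(\rho+\varepsilon)$, which can be made arbitrarily close to $1$. The same holds backward in time, since the time reversal of fBm is an fBm.

Finally, let $(s_n,x_n)\to(s,x)$. The paths $\phi^n_{s_n,\cdot}(x_n)$ are bounded in $C^\beta$. By compactness and continuity of the Young integral, they have limit points, and each limit point is a solution through $(s,x)$. This proves existence. Uniqueness then gives locally uniform convergence of $\phi^n$, and the limit is a flow. ∎

## 3. Reversibility and cancellation for $H\le1/2$

Extend $B$ to all real times. For a path $w$, put $w^{u\pm}_r=w_{u\pm r}-w_u$ for $r\ge0$.

**Lemma 6.** *Let $H\le1/2$. On a suitable probability space there are an increasing filtration $(\mathcal F_u)$ and a decreasing filtration $(\mathcal G_u)$ such that $B^{u-}$ is $\mathcal F_u$-measurable, $B^{u+}$ is $\mathcal G_u$-measurable, and*
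$$\operatorname{Law}(B^{u+}\mid\mathcal F_u)=\operatorname{Law}(B^{u-}\mid\mathcal G_u)\quad\text{almost surely}.\tag{4}$$

*Proof.* For $H=1/2$, use the filtrations generated by past and future increments. For $H<1/2$ it suffices to treat one component, which we represent as a superposition of independent stationary Ornstein–Uhlenbeck processes.

Let $\nu(d\lambda)=c\lambda^{-1-2H}d\lambda$ on $(0,\infty)$, normalized so that $2\int(1-e^{-\lambda t})\,d\nu=t^{2H}$. Let $Z_t(f)$, for $t\in\mathbb R$ and $f\in L^2(\nu)$, be centred Gaussian with
$$\mathbb E\,Z_t(f)Z_s(g)=\int e^{-\lambda|t-s|}fg\,d\nu.$$
The $L^2$ limit $B_t=\lim_{a\downarrow0}(Z_t-Z_0)(1_{[a,\infty)})$ is an fBm. Put $\mathcal F_u=\sigma(Z_r:r\le u)$ and $\mathcal G_u=\sigma(Z_r:r\ge u)$.

For $r\le u\le t$, the variable $Z_t(f)-Z_u(e^{-\lambda(t-u)}f)$ is orthogonal to every $Z_r(g)$. Thus $Z$ is Markov, and both sides of (4) are conditional laws given $Z_u$. The reflection $t\mapsto2u-t$ preserves the law of $Z$, fixes $Z_u$, and exchanges $B^{u+}$ with $B^{u-}$. ∎

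From now on put
$$h=1/n,\qquad W=(B^n,\ B^{2n}-B^n).$$
Polygonal interpolation commutes with reflection at a grid point. So Lemma 6 also holds for $W$ at times $u\in h\mathbb Z$.

Let $t_k=s+k\delta$, $0\le k\le N$, be points of $h\mathbb Z$. Let $w_k$ be the restriction of $W^{t_k+}$ to $[0,\delta]$. The reversal of a driving path is $\check w_r=w_{\delta-r}-w_\delta$. Thus $\check w_k$ is the restriction of $W^{t_{k+1}-}$.

**Lemma 7.** *Let $F(y,w)$ be a real Borel function, bounded by $A$ and $L$-Lipschitz in $y$. Let $y_k^+$ be $\mathcal F_{t_k}$-measurable and $y_k^-$ be $\mathcal G_{t_k}$-measurable. For $\lambda\ge1$, outside an event of probability at most $4e^{-\lambda^2/8}$,*
$$\Big|\sum_{k=0}^{N-1}\big[F(y_k^+,w_k)-F(y^-_{k+1},\check w_k)\big]\Big|\le4A\lambda\sqrt N+L\sum_{k=1}^{N-1}|y_k^+-y_k^-|.$$

*Proof.* Let $m_k(y)$ be the integral of $F(y,\cdot)$ against the common conditional law of $W^{t_k\pm}|_{[0,\delta]}$ given by Lemma 6. The variables $F(y_k^+,w_k)-m_k(y_k^+)$ are forward martingale differences. The variables $F(y^-_{k+1},\check w_k)-m_{k+1}(y^-_{k+1})$ are backward martingale differences. All are bounded by $2A$.

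By Azuma's inequality, each of the two martingale sums exceeds $A\lambda\sqrt N$ in absolute value with probability at most $2e^{-\lambda^2/8}$. What remains is
$$m_0(y_0^+)-m_N(y_N^-)+\sum_{k=1}^{N-1}\big[m_k(y_k^+)-m_k(y_k^-)\big].$$
Each $m_k$ is bounded by $A$ and is $L$-Lipschitz, which gives the claim. ∎

## 4. The a priori estimate

Let $H,\gamma$ be as in Theorem 2. Fix
$$\frac1{2\gamma}<\beta<\beta'<H,\qquad0<\kappa<\gamma\beta-\tfrac12,\qquad\varepsilon=\gamma\beta-\tfrac12-\kappa.$$
Every positive $\kappa<\gamma H-\frac12$ can be obtained in this way. Since $\beta<\frac12$ and $1<\gamma\le2$,
$$\kappa<\tfrac\gamma2+\beta-1\le\beta.\tag{5}$$

A *scale* is a number $2^jh$ with $j\ge0$. Write $f^{[\delta]}$ for the convolution of $f$ with a fixed smooth, compactly supported radial mollifier at length $\sqrt\delta$. Let $\Omega_K$ be the event that $[B]_{\beta'}\le K$ on $[0,1]$. On this event $[W]_{\beta'}\le9K$, and $W$ has length $O(h^{\beta'})$ on intervals of length at most $h$.

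In this section $b,\sigma$ denote smooth periodic coefficients for the equation $dX=b(X)dt+\sigma(X)dW$, with
$$\|b\|_1+\|\sigma\|_\gamma\le K,\qquad\|\nabla^2\sigma\|_\infty\le Kh^{\gamma/2-1}.\tag{6}$$
Let $\Phi$ be the flow, and let $\Psi$ be the flow without drift. Constants depend on $K$, the exponents, the dimensions and the periods, but never on $n$. Matrices carry the operator norm.

We will use variation of constants in the following form. If $Y$ solves the equation of a smooth flow $\Phi$ with an additional forcing term $e_r\,dr$, then
$$Y_t-\Phi_{s,t}(Y_s)=\int_s^t\nabla\Phi_{r,t}(Y_r)\,e_r\,dr.\tag{7}$$

### The linear equation and its discretizations

Define block diagonal matrices
$$g_i=\operatorname{diag}\left(\nabla\sigma_i,\ \begin{pmatrix}0&\sigma_i\\0&0\end{pmatrix}\right).$$
Along $X=\Phi_{s,\cdot}(x)$, let $U_{s,t}(x)$ solve $dU=(g(X)\cdot dW)\,U$ with $U_{s,s}=I$. Its second block is $\left(\begin{smallmatrix}I&\int\sigma(X)dW\\0&1\end{smallmatrix}\right)$. Its first block, denoted by $V$, satisfies
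$$\nabla\Phi_{s,t}(x)=V_{s,t}(x)+\int_s^tV_{r,t}(X_r)\,\nabla b(X_r)\,\nabla\Phi_{s,r}(x)\,dr.\tag{8}$$
So $U$ controls both the displacement and the derivative of the flow.

For a scale $\delta$ and paths $X,w$ on $[0,\delta]$, put
$$P(X,w)=\exp\Big(\tfrac12\big(g^{[\delta]}(X_0)+g^{[\delta]}(X_\delta)\big)\cdot w_{0,\delta}\Big).$$
For $s\le t$ in $\delta\mathbb Z$, let $U^\delta_{s,t}(x)$ be the time-ordered product of these matrices along $\Phi_{s,\cdot}(x)$. By convention $U^{h/2}=U$, defined for all $s\le t$.

Let $Q(X,w)$ be the propagator of $U^{\delta/2}$ over $[0,\delta]$. It is a product of two exponentials if $\delta\ge2h$, and the solution of the linear equation if $\delta=h$.

Call $w$ *admissible* if $w_0=0$, $w$ is linear between points of $\frac h2\mathbb Z$, and $[w]_{\beta'}\le9K$. For admissible $w$ and continuous $X,X'$ we have four properties.

* **(P1)** Replacing $(X,w)$ by $(X_{\delta-\cdot},\check w)$ inverts both $P$ and $Q$.
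* **(P2)** $|P-I|+|Q-I|\le C\delta^{\beta'}$.
* **(P3)** Replacing $X$ by $X'$ changes $P^{\pm1}$ and $Q^{\pm1}$ by at most $C\delta^\kappa\|X-X'\|_\infty$.
* **(P4)** If $\sup_r|X_r-X_0|\le2\delta^\beta$, then $|P-Q|\le C\delta^{\gamma\beta}$.

The first two follow from the definitions. For (P3), the versions of $g$ that occur have Lipschitz constant at most $C\delta^{\gamma/2-1}$; when $\delta=h$ this uses (6). Multiply by $C\delta^\beta$ and apply (5). For (P4), $g$ is $(\gamma-1)$-Hölder and $\|g-g^{[\delta]}\|_\infty\le C\delta^{(\gamma-1)/2}$. Hence both matrices equal $I+g(X_0)\cdot w_\delta+O(\delta^{\gamma\beta})$.

**Proposition 8.** *There are $C,\tau_0>0$ with the following property. For every scale $\tau\le\tau_0$ there is an event $\mathcal A\subset\Omega_K$ with*
$$\mathbb P(\Omega_K\setminus\mathcal A)\le C\exp(-\tau^{-\varepsilon})$$
*on which, for all $x$ and all $0\le s\le t\le1$ with $t-s\le\tau$,*
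$$|\Phi_{s,t}(x)-x|+|\nabla\Phi_{s,t}(x)-I|+|U_{s,t}(x)-I|\le C\max(t-s,h)^\beta.\tag{9}$$
*If moreover $\delta\le\tau$ is a scale and $s,t\in\delta\mathbb Z$, then*
$$|U_{s,t}(x)-U^\delta_{s,t}(x)|\le C\delta^\kappa.\tag{10}$$
*On the same event, these bounds also hold with $b$ replaced by $0$.*

*Proof.* We carry out every step for both drifts, $b$ and $0$. We first choose the event and then argue deterministically.

**Step 1: the event.** Fix a scale $\delta\le\tau$. For admissible $w$, let $\Psi^w$ be the driftless flow driven by $w$. Let $G$ be the set of admissible $w$ such that, for all $r,r'\in[0,\delta]$, the map $\Psi^w_{r,r'}$ is $2$-Lipschitz and moves points by at most $2\delta^\beta$. This set is closed and invariant under reversal.

Let $\mathcal B=\{u:|u-I|\le1/2\}$. Let $\chi$ be a Lipschitz cutoff equal to $1$ on $\mathcal B$ and to $0$ when $|u-I|\ge3/4$. For $y=(x,u,v)$, with $x$ in the torus $\mathbb T$ and $u,v$ matrices, define
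$$F(y,w)=1_G(w)\,\chi(u)\chi(v)\;u^{-1}(P^{-1}Q-I)\,v,$$
where $P,Q$ are evaluated at $(\Psi^w_{0,\cdot}(x),w)$. By (P2)–(P4), $|F|\le C\delta^{\gamma\beta}$ and $F$ is $C$-Lipschitz in $y$.

Take consecutive points $t_0<\dots<t_N$ of $\delta\mathbb Z\cap[0,1]$. Define
$$T_k(x,u,v)=\big(\Phi_{t_k,t_{k+1}}(x),\ U^\delta_{t_k,t_{k+1}}(x)\,u,\ U^{\delta/2}_{t_k,t_{k+1}}(x)\,v\big).$$
This is a bijection determined by $w_k$. For deterministic $z,z'$, the sequences
$$y_k^+=T_{k-1}\cdots T_0z,\qquad y_k^-=T_k^{-1}\cdots T_{N-1}^{-1}z'$$
therefore satisfy the measurability assumptions of Lemma 7.

Apply that lemma with $\lambda=\delta^{-\varepsilon}$ to each entry of $F$, each choice of $(t_0,N)$, and each pair $z,z'$ in a fixed $\delta^4$-net of $\mathbb T\times\mathcal B^2$. There are at most $C\delta^{-C}$ choices. Let $\mathcal A$ be the part of $\Omega_K$ on which all the resulting inequalities hold, at all scales $\delta\le\tau$. Then
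$$\mathbb P(\Omega_K\setminus\mathcal A)\le\sum_{\delta\le\tau}C\delta^{-C}\exp(-\delta^{-2\varepsilon}/8)\le C\exp(-\tau^{-\varepsilon}).$$

**Step 2: the induction hypothesis.** Work on $\mathcal A$. We prove the following statement for $\rho=h/2,h,2h,\dots,\tau$.

> $\mathsf H(\rho)$: For $0\le t-s\le\rho$ and all $x$, each of $|\Phi_{s,t}(x)-x|$, $|\nabla\Phi_{s,t}(x)-I|$ and $|U^\delta_{s,t}(x)-I|$ is at most $\rho^\beta$. The last bound is required for every $\delta\ge h/2$ for which the matrix is defined.

On intervals of length at most $h$, these quantities are $O(h^{\beta'})$ by ordinary differential equation estimates. This proves $\mathsf H(h/2)$ if $\tau_0$ is small.

Now let $\rho\ge h$, and assume the statement for all smaller values. Split an interval of length at most $\rho$ into two pieces, or use (P2) if $\delta=\rho$. For small $\tau_0$ this gives
$$|\nabla\Phi_{s,t}-I|\le\tfrac12,\qquad|U^\delta_{s,t}-I|\le\tfrac12\qquad(0\le t-s\le\rho).\tag{11}$$
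In particular, $\Phi_{s,t}$ and its inverse are $2$-Lipschitz. In the same way, $\mathsf H(\delta/2)$ for the driftless flow shows that every block $w_k$ at a scale $\delta\le\rho$ belongs to $G$.

**Step 3: comparison of consecutive scales.** We claim that
$$|U^\delta_{s,t}(x)-U^{\delta/2}_{s,t}(x)|\le C(t-s)^{1/2}\delta^\kappa\tag{12}$$
for scales $\delta\le\rho$ and $s,t\in\delta\mathbb Z$ with $t-s=N\delta\le\rho$.

Let $X=\Phi_{s,\cdot}(x)$, and let $y_k=(X_{t_k},u_k,v_k)$ be the orbit of $(x,I,I)$ under the maps $T_k$. By (11), $u_k,v_k\in\mathcal B$. Write $u_{k+1}=P_ku_k$ and $v_{k+1}=Q_kv_k$, and put $f_k=u_k^{-1}v_k$. Then
$$f_{k+1}-f_k=u_k^{-1}(P_k^{-1}Q_k-I)v_k=-u_{k+1}^{-1}(P_kQ_k^{-1}-I)v_{k+1}.$$

On the $k$th block, (7) and $w_k\in G$ show that $X$ is within $C\delta$ of the driftless trajectory started at $X_{t_k}$. Likewise, the reversal of $X$ is within $C\delta$ of the driftless trajectory started at $X_{t_{k+1}}$ and driven by $\check w_k$. By (P1) and (P3),
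$$f_{k+1}-f_k=F(y_k,w_k)+O(\delta^{1+\kappa})=-F(y_{k+1},\check w_k)+O(\delta^{1+\kappa}).$$
Adding the two expressions and summing gives
$$2(f_N-I)=\sum_{k=0}^{N-1}\big[F(y_k,w_k)-F(y_{k+1},\check w_k)\big]+O(N\delta^{1+\kappa}).\tag{13}$$

Choose net points $z,z'$ within $\delta^4$ of $y_0,y_N$, respectively. Telescoping the matrix products and using (11) and (P3) shows that $U^\delta_{t_k,t_l}$ and $U^{\delta/2}_{t_k,t_l}$ are $CN$-Lipschitz in the starting point. So are their matrix inverses. The flow is $2$-Lipschitz in both time directions. Consequently,
$$|y_k^+-y_k|+|y_k^--y_k|\le CN\delta^4\le C\delta^3.$$
We may thus replace the two occurrences of $y$ in (13) by $y^+$ and $y^-$, at a cost of $CN\delta^3$. The inequality from Step 1 now gives
$$|f_N-I|\le C\delta^{\gamma\beta-\varepsilon}\sqrt N+CN\delta^{1+\kappa}\le C(N\delta)^{1/2}\delta^\kappa.$$
Since $v_N-u_N=u_N(f_N-I)$, this proves (12).

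**Step 4: closing the induction.** Consider an interval $[k\ell,(k+1)\ell]$, where $\ell\le\rho$ is a scale. Apply (P2) at scale $\ell$ and sum (12) over the finer scales. For every $\delta\le\ell$, including $\delta=h/2$, we obtain on this interval
$$|U^\delta-I|\le C\ell^{\beta'}+C\ell^{1/2+\kappa}\le C\ell^{\beta'}.$$

An interval of length at most $\rho$ on which $U^\delta$ is defined is a union of such intervals, with $\ell\ge\delta$ and at most two of each length. For $U$ itself there may also be two end pieces shorter than $h$. Multiplying the matrices gives $|U^\delta_{s,t}-I|\le C\rho^{\beta'}$.

The second block of $U$ and the boundedness of $b$ give the same bound for $|\Phi_{s,t}(x)-x|$. Equations (8) and (11) give it for $|\nabla\Phi_{s,t}-I|$.

The constants do not depend on the induction step. Choosing $\tau_0$ so that $C\tau_0^{\beta'-\beta}\le1$ proves $\mathsf H(\rho)$. This gives (9), and summing (12) over scales gives (10). ∎

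## 5. Proof of Theorem 2

We assume that $b,\sigma$ are periodic until §5.5.

### 5.1 Comparing $n$ with $2n$

Put $b_n=b^{[h]}$ and $\sigma_n=\sigma^{[h]}$. Since the mollifier is even,
$$\|b-b_n\|_\infty\le Ch^{1/2},\qquad\|\sigma-\sigma_n\|_\infty\le Ch^{\gamma/2}.$$
Consider the system
$$dX=b_n(X)\,dt+\sigma_n(X)\big(dB^n+\sin\theta\;d(B^{2n}-B^n)\big),\qquad d\theta=0.\tag{14}$$
It satisfies (6) for all sufficiently large $K$, independently of $n$. Write $\Phi^{n,\theta}$ for its $X$-flow. For $h\le\tau\le\tau_0$, let $\mathcal A(n,\tau)$ be the event of Proposition 8 for this system and the largest scale not exceeding $\tau$.

**Lemma 9.** *On $\mathcal A(n,\tau)$, for all $s,t\in[0,1]$ and with $\Lambda=C^{1+|t-s|/\tau}$, the maps $\Phi^{n,\theta}_{s,t}$ are $\Lambda$-Lipschitz and*
$$\|\phi^n_{s,t}-\Phi^{n,0}_{s,t}\|_\infty+\|\phi^{2n}_{s,t}-\Phi^{n,0}_{s,t}\|_\infty\le\Lambda h^\kappa.\tag{15}$$
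*The same holds without drift. Replacing $b$ by another bounded Lipschitz drift $b'$ changes $\phi^n_{s,t}$ by at most $\Lambda(h^\kappa+\|b-b'\|_\infty)$.*

*Proof.* The Lipschitz bound follows by composing the estimates (9), after decreasing $\tau_0$ if necessary.

Let $e$ be the unit vector in the $\theta$ direction. The vector fields multiplying $dB^n$ do not depend on $\theta$, and $B^{2n}-B^n$ vanishes on $h\mathbb Z$. Hence the first block of $U^h$ fixes $e$. By (10),
$$|V_{s,t}e-e|\le Ch^\kappa\qquad(0\le t-s\le\tau/2);$$
the end pieces off the grid contribute only $O(h^\beta)$. The drift does not depend on $\theta$ either. So (8) and Gronwall's lemma give $|\partial_\theta\Phi^{n,\theta}_{s,t}|\le Ch^\kappa$ on these intervals. Composition and inversion give $|\partial_\theta\Phi^{n,\theta}_{s,t}|\le\Lambda h^\kappa$ for all $s,t$.

The trajectories of $\phi^n$ and $\phi^{2n}$ solve (14) with $\theta=0$ and $\theta=\pi/2$, respectively, up to a forcing term. By (5), this term is bounded by
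$$C\big(h^{1/2}+h^{\gamma/2+\beta-1}\big)\le Ch^\kappa.$$
Formula (7) proves (15). Changing the drift adds at most $\|b-b'\|_\infty$ to the forcing. ∎

### 5.2 Limits along doubling sequences

Fix $0<\eta<1$ and put $\tau_{n,j}=n^{-\eta}(1+j)^{-1/2}$. The series $\sum_{n,j}\exp(-\tau_{n,j}^{-\varepsilon})$ converges. So, almost surely on $\Omega_K$, the event $\mathcal A(n2^j,\tau_{n,j})$ occurs for all but finitely many pairs $(n,j)$. For these pairs,
$$\|\phi_{s,t}^{n2^j}-\phi_{s,t}^{n2^{j+1}}\|_\infty\le C^{1+|t-s|n^\eta\sqrt{1+j}}\,(n2^j)^{-\kappa}.$$
This is summable in $j$. Letting $K\to\infty$, we conclude that almost surely $\phi^{n2^j}$ converges uniformly to a flow $\phi^{(n)}$, for every $n$. Moreover, for all large $n$,
$$\|\phi^n_{s,t}-\phi^{(n)}_{s,t}\|_\infty\le Cn^{-\kappa}\qquad\text{if }|t-s|\le n^{-\eta}.\tag{16}$$

For fixed $\tau\le\tau_0$, let $\mathcal A_n(\tau)=\limsup_j\mathcal A(n2^j,\tau)$. By Fatou's lemma,
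$$\mathbb P(\Omega_K\setminus\mathcal A_n(\tau))\le C\exp(-\tau^{-\varepsilon}).\tag{17}$$
On $\mathcal A_n(\tau)$, the flow $\phi^{(n)}$ is a uniform limit of flows $\Phi^{n2^j,0}$ that satisfy Proposition 8. In particular,
$$\sup_{s,t}\operatorname{Lip}\phi^{(n)}_{s,t}\le C^{1+1/\tau},\qquad\sup_{|t-s|\le\tau}\|\phi^{(n)}_{s,t}-\mathrm{id}\|_\infty\le C\tau^\beta.\tag{18}$$
The union of these events over $K$ and $\tau$ has full probability.

### 5.3 Stability and convergence

Let $(b',\sigma')$ have the same periods and obey the same norm bounds as $(b,\sigma)$. Suppose $0<\Delta=\|\sigma-\sigma'\|_\gamma\le1$. Apply (18) to the system on $\mathbb R^{d+1}$ with $d\theta=0$ and diffusion coefficient
$$\sigma(x)+\Delta^{-1}\sin\theta\,\big(\sigma'(x)-\sigma(x)\big).$$
Its norm is bounded independently of $\Delta$. Compare $\theta=0$ with $\theta=\arcsin\Delta$, and then change the drift using Lemma 9. Outside a subset of $\Omega_K$ of probability at most $C\exp(-\tau^{-\varepsilon})$, we obtain on $\Omega_K$
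$$\big\|\phi^{(n)}[b,\sigma]-\phi^{(n)}[b',\sigma']\big\|_\infty\le C^{1+1/\tau}\big(\|b-b'\|_\infty+\|\sigma-\sigma'\|_\gamma\big).\tag{19}$$

A uniformly convergent sequence that is bounded in $\mathrm{Lip}^\gamma$ converges in $\mathrm{Lip}^{\bar\gamma}$ for every $\bar\gamma<\gamma$. Applying (19) with $1/(2H)<\bar\gamma<\gamma$ proves the continuity assertion of (c) for each $\phi^{(n)}$.

We now use the standard fact that, for $H>1/4$, the lifts of $B^n$ converge in probability to the canonical lift of $B$ in the $1/p$-Hölder rough path topology, for $p>1/H$ ([CQ]; [FV, Ch. 15]). For smooth coefficients, Lyons' continuity theorem therefore identifies every $\phi^{(n)}$ with the rough path flow. Mollifying the coefficients and using the continuity just proved, we find that $\phi^{(n)}=\phi^{(1)}=:\phi$ almost surely in general.

Finally, divide $[s,t]$ into $O(n^\eta)$ intervals of length at most $n^{-\eta}$. Telescoping with (16) and the Lipschitz bound for $\phi$ gives $\|\phi^n-\phi\|_\infty=O(n^{\eta-\kappa})$ almost surely. Since $\eta$ can be arbitrarily small and $\kappa$ arbitrarily close to $\gamma H-\frac12$, this proves (a).

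### 5.4 The equation and uniqueness

Work on $\mathcal A_1(\tau)$, where all scales are dyadic numbers.

*Part (b).* Take the second block of (10) for the system (14) at $\theta=0$. On dyadic grid intervals of length at most $\tau/2$, it says that $\int\sigma_n(X)\,dB^n$ differs by $O(\delta^\kappa)$ from a trapezoidal sum of mesh $\delta$. The coefficient in this sum is within $C\delta^{\gamma/2}$ of $\sigma$. By (5), replacing it by $\sigma$ costs at most $C\delta^{\gamma/2+\beta-1}\le C\delta^\kappa$. Pass to the limit in $n$, add over finitely many short intervals, and let $\delta\to0$. Continuity of $X$ handles endpoints off the grid.

*Part (d).* Decrease $\gamma'$ if necessary, and choose $p$ so that
$$1/H<p<\gamma'+1<\lfloor1/H\rfloor+1.$$
We use Davie's Euler estimate ([D]; [FV, Ch. 10]). It states that for $\sigma\in\mathrm{Lip}^{\gamma'}$ and a piecewise smooth driver, the driftless solution differs from its Euler expansion of order $\lfloor p\rfloor$ by at most $C|t-s|^{(\gamma'+1)/p}$. The constant depends on the driver only through its $1/p$-Hölder rough path norm.

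This estimate passes to the limit flow $\psi$ without drift, along a subsequence on which the lifts of $B^n$ converge almost surely. Also, (7) and (9) give in the limit
$$\phi_{s,t}(x)-\psi_{s,t}(x)=b(x)(t-s)+O(|t-s|^{1+\beta})$$
on short intervals. Hence, for some $q>1$ and all sufficiently short intervals,
$$\|\phi_{s,t}-\mathcal E_{s,t}\|_\infty\le C|t-s|^q.$$

The trajectories of $\phi$ are therefore rough solutions. Conversely, let $Y$ be any rough solution. For every partition of $[s,t]$, the Lipschitz bound for $\phi$ gives
$$|Y_t-\phi_{s,t}(Y_s)|\le C\sum_k\Big(|Y_{t_{k+1}}-\mathcal E_{t_k,t_{k+1}}(Y_{t_k})|+|t_{k+1}-t_k|^q\Big).$$
The right side tends to zero with the mesh. This proves (d).

### 5.5 Removing periodicity

For each $z\in\mathbb Z^d$, choose coefficients of period $10$ that agree with $(b,\sigma)$ on $z+[-3,3]^d$, with norms bounded uniformly in $z$. Let $\phi^z$ be their flow. By (17), (18) and Borel–Cantelli, almost surely there is $c>0$ such that
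$$\|\phi^z_{s,t}-\mathrm{id}\|_\infty\le1\qquad\text{for all }z\text{ and all }|t-s|\le c/(1+|z|).$$
The finitely many exceptional $z$ are handled by continuity and a decrease of $c$.

The Wong–Zakai flows for these periodic coefficients converge uniformly to $\phi^z$. So there is $c'>0$ with the following property. For each $R$ and all large $n$, a trajectory of $\phi^n$ at a point $|x|\le R$ needs time at least $c'/(1+|x|)$ to move farther than $2$.

The harmonic series diverges. Hence, for large $n$, all trajectories started in a given bounded set remain in a fixed random ball throughout $[0,1]$. There they coincide with the trajectories for a periodic modification of $(b,\sigma)$ outside a larger ball. Applying the periodic results to a sequence of such modifications defines $\phi$ and proves (a)–(c). It also proves (d), because every rough solution is bounded. ∎

## 6. Proof of Theorem 3

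We construct a cascade in which each spatial scale triggers a displacement at the next larger one. Put
$$\vartheta=\gamma+1-\frac1{2H}\in(0,1),\qquad1<q<1/\vartheta,\qquad N_j=2^{\,j+q^j}.$$
Choose $\chi\in C_c^\infty((1,2))$ equal to $1$ on $[5/4,7/4]$. Choose a smooth function $\eta$ with $\eta(0)=0$ and $\eta(u)=1$ for $|u|\ge1$.

Use coordinates $(r,\xi,y^0,y^1)$, reading the superscripts of $y$ modulo $2$. Define
$$b=\partial_r,\qquad\sigma_1=\partial_\xi,\qquad\sigma_2=\sum_{j\ge1}N_j^{-\gamma}\chi(2^jr)\cos(N_j\xi)\,\eta(N_jy^{j+1})\,\partial_{y^j}.$$
The summands have disjoint supports and uniformly bounded $\mathrm{Lip}^\gamma$ norms, so $\sigma_2\in\mathrm{Lip}^\gamma$. On $\{r\ge2^{-k}\}$ only finitely many terms are present. By Theorem 2, the forward Wong–Zakai trajectories started in $\{r>0\}$ therefore converge almost surely. We show that their limit has no continuous extension to the origin at time $0$.

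**The size of the kicks.** Put
$$f_j(t)=\chi(2^jt)\cos(N_jB^1_t),\qquad\zeta_j=N_j^{-\gamma}\int f_j\,dB^2.$$
Given $B^1$, the integral is a Wiener integral, with variance
$$v_j=\|f_j\|_*^2,\qquad\|f\|_*^2=c_H\iint_{\mathbb R^2}|f(t)-f(s)|^2\,|t-s|^{2H-2}\,ds\,dt.$$
It is the limit in probability of the corresponding polygonal integrals. Indeed, those are Wiener integrals of step functions at $\|\cdot\|_*$-distance $O(n^{1/2-H-\beta})$ from $f_j$, for $1/2-H<\beta<H$.

We claim that almost surely
$$|\zeta_j|=N_j^{-\vartheta+o(1)}.\tag{20}$$

For the upper bound on $v_j$, note that $\mathbb E|f_j(t)-f_j(s)|^2\le C\min(1,N_j^2|t-s|^{2H})$. Since $1/4<H<1/2$, integration gives $\mathbb Ev_j\le CN_j^{1/H-2}$. Hence $v_j\le2^jN_j^{1/H-2}$ for all large $j$.

For the lower bound, put $\ell_j=N_j^{-1/H}$ and
$$A_j=\{(s,t):s,t\in2^{-j}[5/4,7/4],\ \ell_j\le t-s\le2\ell_j\}.$$
For large $j$, the area of $A_j$ is at least $c2^{-j}\ell_j$. On $A_j$,
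$$|f_j(t)-f_j(s)|=2\,\Big|\sin\frac{N_j(B^1_t+B^1_s)}2\Big|\,\Big|\sin\frac{N_j(B^1_t-B^1_s)}2\Big|.$$
Both Gaussian arguments have variance at least $1/4$. Thus $\mathbb P(|f_j(t)-f_j(s)|\le4^{-j})\le C2^{-j}$. By Markov's inequality and Borel–Cantelli, for all large $j$ the difference exceeds $4^{-j}$ on at least half of $A_j$. Hence $v_j\ge c2^{-5j}N_j^{1/H-2}$.

Finally, $N_j^\gamma\zeta_j/\sqrt{v_j}$ is standard normal. Its absolute value therefore lies in $[2^{-j},2^j]$ for all large $j$. Since $2^j=N_j^{o(1)}$, this proves (20).

**The cascade.** By (20) and $1<q<1/\vartheta$, there is a random $j_0\ge2$ such that
$$|\zeta_j|\ge\frac2{N_{j-1}}+\sum_{i>j}|\zeta_i|\qquad(j\ge j_0).\tag{21}$$
For $k\ge j_0$, start at time $s_k=2^{-k}$ from either of the points
$$x_k=(s_k,B^1_{s_k},N_k^{-1},N_k^{-1}),\qquad x'_k=(s_k,B^1_{s_k},0,0).$$
Along both limiting trajectories, $r=t$ and $\xi=B^1_t$. Call $[2^{-j},2^{-j+1}]$ stage $j$; the stages occur in the order $j=k,k-1,\dots$. During stage $j$, the coordinate $y^{j+1}$ is constant, and $y^j$ changes by $\eta(N_jy^{j+1})\zeta_j$.

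From $x'_k$, the vector $y$ stays at zero. From $x_k$, we have $|y^{j+1}|\ge1/N_j$ at the start of each stage $j\ge j_0$. This is true for $j=k$. If it is true up to stage $j$, then (21) shows that at the end of that stage
$$|y^j|\ge|\zeta_j|-\sum_{i>j}|\zeta_i|-N_k^{-1}\ge N_{j-1}^{-1},$$
which continues the induction.

At time $2^{-j_0+1}$, the two trajectories are therefore at distance at least $1/N_{j_0-1}$, for every $k\ge j_0$. Yet $(s_k,x_k)$ and $(s_k,x_k')$ both tend to $(0,0)$. A locally uniform limit of a subsequence of $\phi^n$ would be continuous and would contain these trajectories. This is impossible. ∎
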